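\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}

\title[The Michael--Simon inequality under Ricci bounds]{The Michael--Simon and isoperimetric inequalities for hypersurfaces under Ricci curvature bounds}
\author{Claude}
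\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $L^1$ Michael--Simon inequality for hypersurfaces with no assumption on the ambient sectional curvature. We require a lower Ricci bound, volume noncollapsing, and a bound for the integral of the scalar curvature on small balls which improves on the scale invariant one by an arbitrarily small power. This covers noncollapsed manifolds with bounded Ricci curvature, and manifolds with Ricci curvature and injectivity radius bounded below. In particular, minimal hypersurfaces of a Ricci-flat manifold with Euclidean volume growth satisfy a Euclidean isoperimetric inequality, with a constant depending only on the dimension and the asymptotic volume ratio. This is false in every higher codimension. Other consequences are density estimates for varifolds, a Minkowski inequality for arbitrary closed hypersurfaces, and a filling inequality for cycles of codimension two.
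\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Sobolev inequality for submanifolds of Euclidean space was discovered in the early 1970s by W. Allard \cite{Al} and by J. Michael and L. Simon \cite{MS}. Its constant does not depend on the submanifold, which enters only through its mean curvature $H$. This has made it a basic tool in the theory of minimal surfaces, and it is natural to ask how much ambient geometry it needs.

Let $n\ge2$ and let $M^{n+m}$ be a complete Riemannian manifold. We say that the \emph{Michael--Simon inequality} holds at scale $r_0\in(0,\infty]$ if
\begin{equation}\label{e:MS}
\Big(\int_\Sigma h^{\frac n{n-1}}\Big)^{\frac{n-1}n}\le C\Big(\int_\Sigma\big(|\nabla^\Sigma h|+h|H|+r_0^{-1}h\big)+\int_{\partial\Sigma}h\Big)
\end{equation}
for every compact immersed $n$-dimensional submanifold $\Sigma$, possibly with boundary, and every positive smooth function $h$ on $\Sigma$. For $h=1$, $H=0$ and $r_0=\infty$ this is the isoperimetric inequality for minimal submanifolds. Inequality \eqref{e:MS} is known in the following situations:
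\begin{itemize}
\item the sectional curvature is bounded above and the injectivity radius is bounded below, by D. Hoffman and J. Spruck \cite{HS};
\item the sectional curvature is nonnegative and the asymptotic volume ratio $\mathrm{AVR}$ is positive, by S. Brendle \cite{Br}. Here $r_0=\infty$, and the constant is sharp for $m\le2$. The curvature condition was later relaxed to the nonnegativity of an intermediate Ricci curvature \cite{MW,KLR};
\item the sectional curvature is nonnegative and the balls of radius $r_0$ are noncollapsed, by D. Impera, M. Rimoldi and G. Veronelli \cite{IRV}.
\end{itemize}

The Sobolev inequality of $M$ itself needs much less, namely a lower Ricci bound and noncollapsing \cite{Va,IRV}. Moreover, none of the above sign conditions holds on a nonflat Ricci-flat manifold. In codimension $m\ge2$ the gap cannot be closed, as the Eguchi--Hanson metric shows (Remark \ref{r:codim}). This leaves the case of hypersurfaces.

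For $\Ric\ge0$ and $\mathrm{AVR}>0$, two partial results are known. L. Benatti, M. Fogagnolo and L. Mazzieri \cite{BFM} bound $\int_{\partial\Omega}|H|$ from below in terms of the perimeter of the outward minimizing hull of $\Omega$, which can be far smaller than $|\partial\Omega|$. Q. Deng \cite{De} has recently proved the $L^2$ version of \eqref{e:MS} for closed embedded hypersurfaces and $n\ge3$. Neither result gives an isoperimetric inequality.

The ABP method used in \cite{Br,IRV} does not apply either. It requires the trace of the Hessian of a distance function over $T\Sigma$. The Ricci curvature controls this trace only along geodesics which leave $\Sigma$ orthogonally.

Our main result establishes \eqref{e:MS} under assumptions on the Ricci tensor and the volume alone.

\begin{theorem}\label{t:main}
Let $M^{n+1}$, $n\ge2$, be a complete Riemannian manifold. Suppose that, for some $r_0,v,K>0$ and $\beta\in(0,1)$,
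\begin{gather}
\Ric\ge-Kr_0^{-2},\qquad \inf_{x\in M}|B_{r_0}(x)|\ge v\,r_0^{n+1},\label{e:hyp1}\\
\int_{B_r(x)}\Scal\le K\Big(\frac r{r_0}\Big)^{\beta}r^{n-1}\qquad\text{for all }x\in M,\ 0<r\le r_0.\label{e:hyp2}
\end{gather}
Then \eqref{e:MS} holds for all compact immersed hypersurfaces of $M$, with $C=C(n,v,K,\beta)$.
\end{theorem}

We do not assume that $\Sigma$ is embedded, two-sided or stable, nor that its area ratios are bounded. Condition \eqref{e:hyp2} is automatic in the classical settings of the convergence theory for Ricci curvature.

\begin{corollary}\label{c:classes}
Inequality \eqref{e:MS} holds for hypersurfaces of a complete manifold $M^{n+1}$, with $r_0=1$ and a constant depending only on $n$ and the listed bounds, in each of the following cases:
\begin{enumerate}
\item $|\Ric|\le K$ and $\inf_x|B_1(x)|\ge v$;
\item $\Ric\ge-K$, $\inf_x|B_1(x)|\ge v$ and $\sup_x\|\Scal\|_{L^q(B_1(x))}\le K$ for some $q>\frac{n+1}2$;
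\item $\Ric\ge-K$ and $\operatorname{inj}(M)\ge v$.
\end{enumerate}
\end{corollary}

In the Ricci-flat case the lower-order term disappears. This case includes all complete Calabi--Yau manifolds of maximal volume growth, whatever the singularities of their tangent cones at infinity.

\begin{corollary}\label{c:flat}
Let $M^{n+1}$ be complete and Ricci-flat, with $\mathrm{AVR}\ge v>0$. Then \eqref{e:MS} holds for hypersurfaces with $r_0=\infty$ and $C=C(n,v)$. In particular:
\begin{enumerate}
\item every compact minimal hypersurface satisfies $|\Sigma|^{\frac{n-1}n}\le C|\partial\Sigma|$;
\item every closed hypersurface satisfies $|\Sigma|^{\frac{n-1}n}\le C\int_\Sigma|H|$;
\item every integral $(n-1)$-cycle $\Gamma$ which bounds an integral current of finite mass bounds one of mass at most $C\,\mathbf M(\Gamma)^{\frac n{n-1}}$.
\end{enumerate}
\end{corollary}

The central step is a substitute for the monotonicity formula, Theorem \ref{t:density}. Under \eqref{e:hyp1} and \eqref{e:hyp2}, for a properly immersed minimal hypersurface without boundary it gives
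\[
|\Sigma\cap B_r(x)|\le C_\alpha\,(r/R)^\alpha\,|\Sigma\cap B_R(x)|\qquad\text{for all }\alpha<n,\ r\le R\le r_0 .
\]
Its proof has three ingredients, and the first two rely on the codimension being one.
\begin{itemize}
\item[a)] The Newtonian potential of the area measure of a minimal hypersurface is convex, up to an error which Bochner's formula bounds in $L^2$. The underlying cancellation between the two sides of a hypersurface goes back to H. I. Choi and A. N. Wang \cite{CW}, and it also drives Deng's proof. We use it to estimate on $\Sigma$ a Hessian which is small only in $L^2(M)$.
\item[b)] In harmonic coordinates the Christoffel symbols are not uniformly bounded. Their contribution to the first variation of hypersurfaces can nevertheless be compensated by a \emph{bounded} vector field, built from the fundamental solution of the Stokes system. This is what allows the mean curvature to be measured in $L^1$.
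\item[c)] A blow-up argument, with an induction on the volume ratio, deals with the singularities of the limit spaces. It uses the theory of J. Cheeger, T. Colding and A. Naber \cite{CC1,CC2,CN}.
\end{itemize}

We have not been able to remove \eqref{e:hyp2}. It excludes conical singularities of codimension two in the limit spaces, along which the errors in b) are no longer summable over scales. Whether \eqref{e:hyp1} alone implies \eqref{e:MS} for hypersurfaces remains open. Also, our constants come from compactness and are not explicit.

The paper is organized as follows. Sections \ref{s:bochner} and \ref{s:harm} contain a) and b). The density estimate is proved in Section \ref{s:density}, and Theorem \ref{t:main} in Section \ref{s:MS}. The last section collects the consequences.

\section{A general Bochner estimate}\label{s:bochner}

Put $N=n+1$. Throughout the paper we fix $\theta>0$, $\beta\in(0,1)$ and $\alpha\in[n-\frac1{10},n)$, and constants $C$ may depend on $n,\theta,\beta,\alpha$. Let $\cM(\kappa)$ be the class of complete connected $N$-manifolds such that
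\begin{equation}\label{e:class}
\Ric\ge-\kappa^2,\qquad |B_r(x)|\ge\theta r^N,\qquad\int_{B_r(x)}|\Ric|\le(\kappa r)^\beta r^{n-1}
\end{equation}
for all $x$ and all $r\le1/\kappa$. These classes increase with $\kappa$, and $(M,r^{-2}g)\in\cM(\kappa r)$ if $(M,g)\in\cM(\kappa)$. In Theorem \ref{t:main} we have $|\Ric|\le\Scal+2NKr_0^{-2}$. So, by Bishop--Gromov, each component of $M$ lies in $\cM(C/r_0)$, with $\theta$ and $C$ depending only on $n,v,K,\beta$.

In this section only the first two conditions in \eqref{e:class} are used. We take $\kappa$ small, center all balls at a point $o$, and write $d=d(o,\cdot)$ and $\Ric_\kappa=\Ric+\kappa^2g\ge0$. Varopoulos' inequality \cite{Va} at scale $1/\kappa$ gives
\begin{equation}\label{e:sob}
\|f\|_{N/(N-1)}\le C\|\nabla f\|_1\qquad\text{for $f$ supported in }B_{10}.
\end{equation}
We use its standard consequences by Moser iteration, as well as the Cheng--Yau gradient estimate and the cutoff functions with bounded gradient and Laplacian of \cite{CC1}.

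A \emph{stress} is a Lipschitz field $T$ of nonnegative symmetric $2$-tensors. We set
\[
\mu=\tr T,\qquad S=\mu g-T .
\]
Stresses are smoothed hypersurfaces. If $T$ is $\xi\otimes\xi$ times the area measure, with $\xi$ the unit normal, then $S$ is the tangential projection times the area measure, and $-\dv S$ is the first variation.

Let $\zeta(t)=(1-t^2)_+^N$. For a measure $\mu$ we consider the smoothed area ratio
\begin{equation}\label{e:F}
F(R)=R^{-n}\int\zeta(d/R)\,d\mu,\qquad\text{so that}\qquad-F'(1)=\int\big(n\zeta(d)+d\,\zeta'(d)\big)\,d\mu .
\end{equation}

\begin{proposition}\label{p:general}
For every $\epsilon>0$ there is $\delta=\delta(\epsilon)>0$, and for every $\Lambda>0$ there is $\tau=\tau(\epsilon,\Lambda)>0$, with the following property. Let $M\in\cM(\delta)$ satisfy
\begin{equation}\label{e:conical}
8^{-N}|B_8|-9^{-N}|B_9|\le\delta .
\end{equation}
Let $T$ be a stress on $\overline B_1$ with $\mu>0$ and
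\[
\int_{B_1}\mu\le1,\qquad\int_{B_r(y)\cap B_1}\mu\le\Lambda r^\alpha\ \ \text{for all }y,r,\qquad\int_{B_1}|\dv S|^{3/2}\mu^{-1/2}\le\tau .
\]
Then $\int(n\zeta(d)+d\,\zeta'(d))\,\mu\le\epsilon$.
\end{proposition}

It will be essential that $\delta$ does not depend on $\Lambda$. We need two lemmas.

\begin{lemma}\label{l:energy}
Let $T$ be a stress supported in $\overline B_1$, and let $|\mu|=\int\mu$. Let $w$ solve $\Delta w=\mu$, with zero boundary values, on a smooth domain between $B_9$ and $B_{10}$. Set $q=\frac N{N-2}$ and
\[
E=\nabla^2w-T,\qquad Q^2=|\mu|^2+\int_{B_3}\big(|E|^2+\Ric_\kappa(\nabla w,\nabla w)\big).
\]
Then
\begin{align}
\int|\nabla w|^p\mu&\le C_p\big(Q\,\|\nabla w\|^p_{L^{2p}(B_3)}+|\mu|^{p+1}\big)\qquad\text{for }p\ge1,\label{e:a}\\
\|\nabla w\|_{L^{2q}(B_3)}&\le CQ,\label{e:b}\\
Q^2&\le C\int|\nabla w|\,|\dv S|+C|\mu|^2.\label{e:c}
\end{align}
\end{lemma}

\begin{proof}
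We have $w\in W^{3,p}_{\rm loc}$ for all $p<\infty$. By \eqref{e:sob}, the Green function is at most $Cd(x,y)^{2-N}$. The gradient estimate then gives
\begin{equation}\label{e:green}
|\nabla w|(x)\le C\int d(x,y)^{-n}\mu(y)\,dy\qquad\text{on }B_5 .
\end{equation}
In particular $|\nabla w|\le C|\mu|$ on $B_5\setminus B_2$.

Since $T\ge0$,
\[
\dv(|\nabla w|^p\nabla w)=|\nabla w|^p\mu+p|\nabla w|^{p-2}(T+E)(\nabla w,\nabla w)\ge|\nabla w|^p(\mu-p|E|).
\]
Integrate this against a cutoff $\chi$ equal to $1$ on $B_2$ and supported in $B_3$. Cauchy--Schwarz then gives \eqref{e:a}.

Next, $|\nabla^2w|\le\mu+|E|$ and $(q+1)\frac N{N-1}=2q$. Applying \eqref{e:sob} to $\chi|\nabla w|^{q+1}$ and using \eqref{e:a}, we get
\[
\|\nabla w\|_{L^{2q}(B_3)}^{q+1}\le CQ\|\nabla w\|_{L^{2q}(B_3)}^q+C|\mu|^{q+1}.
\]
This implies \eqref{e:b}.

Finally, since $\tr E=0$ and $|T|\le\mu$, expanding $\nabla^2w=T+E$ gives
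\[
|\nabla^2w|^2-(\Delta w)^2+2\langle S,\nabla^2w\rangle=|E|^2+\mu^2-|T|^2\ge|E|^2 .
\]
By Bochner's formula,
\[
\dv\big(\tfrac12\nabla|\nabla w|^2-\Delta w\,\nabla w\big)=|\nabla^2w|^2-(\Delta w)^2+\Ric(\nabla w,\nabla w).
\]
Integrate against a cutoff with bounded Laplacian, equal to $1$ on $B_3$ and supported in $B_4$. We obtain
\[
Q^2\le-2\int\langle\dv S,\nabla w\rangle+C|\mu|^2+\kappa^2\int_{B_3}|\nabla w|^2 .
\]
For small $\kappa$ the last term is absorbed by means of \eqref{e:b}, and \eqref{e:c} follows.
\end{proof}

The second lemma is due to Cheeger and Colding \cite{CC1}. We recall the proof, since we need to keep the Ricci term. We write $\Psi$ for quantities tending to $0$ with $\delta$.

\begin{lemma}\label{l:cone}
If $M\in\cM(\delta)$ satisfies \eqref{e:conical}, there is a function $u$ on $B_3$ such that
\[
\Delta u=N,\qquad|\nabla u|\le d+\Psi,\qquad\int_{B_3}\big(|\nabla^2u-g|^2+\Ric_\delta(\nabla u,\nabla u)\big)\le\Psi .
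\]
\end{lemma}

\begin{proof}
By Laplacian comparison, the measure $\lambda=N-\Delta(d^2/2)$ is at least $-C\delta^2$ on $B_{10}$. Its integral against the function $\int_{\max\{d,8\}}^9s^{-N-1}ds$ on $B_9$ equals the left side of \eqref{e:conical}. Hence $|\lambda|(B_8)\le C\delta$.

Solve $\Delta u=N$, with boundary values $d^2/2$, on a smooth domain between $B_7$ and $B_8$. Then $|u|\le C$, and $|\nabla u|\le C$ on $B_6$. Moreover
\[
\int|\nabla(u-d^2/2)|^2=-\int(u-d^2/2)\,d\lambda\le C\delta .
\]
It follows that $|u-d^2/2|\le\Psi$ on $B_5$, and that $\Phi=|\nabla u|^2-2u$ has norm at most $\Psi$ in $L^1(B_5)$. Now $\frac12\Delta\Phi=|\nabla^2u-g|^2+\Ric(\nabla u,\nabla u)$. Integration against a cutoff with bounded Laplacian gives the integral estimate. Since $\Delta\Phi\ge-C\delta^2$, the mean value inequality gives $\Phi\le\Psi$ on $B_3$, and hence the gradient bound.
\end{proof}

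\begin{proof}[Proof of Proposition \ref{p:general}]
Apply Lemma \ref{l:energy} to $T'=\zeta(d)T$, for which $|\dv S'|\le|\zeta'|\mu+\zeta|\dv S|$. We claim that $Q\le C$, independently of $\Lambda$, if $\tau$ is small.

Since $|\zeta'|\le C\zeta^{1/q}$, H\"older's inequality, \eqref{e:a} and \eqref{e:b} give
\[
\int|\nabla w||\zeta'|\mu\le C\Big(\int|\nabla w|^q\mu'\Big)^{1/q}\le CQ^{2-2/N}.
\]
The $L^6$ norm of $x\mapsto r^{-n}\int_{B_r(x)}\mu'$ is at most $Cr^{-n}(\Lambda r^\alpha)^{5/6}r^{N/6}$. The total power of $r$ is positive, because $n-\alpha\le\frac1{10}$. Summing over dyadic $r$ in \eqref{e:green}, we get $\|\nabla w\|_{L^6(B_3)}\le C_\Lambda$. So, by \eqref{e:a} with $p=3$,
\[
\int|\nabla w|\,\zeta\,|\dv S|\le\tau^{2/3}\Big(\int|\nabla w|^3\mu'\Big)^{1/3}\le C_\Lambda\tau^{2/3}(Q+1)^{1/3}.
\]
If $C_\Lambda\tau^{2/3}\le1$, the claim follows from \eqref{e:c}.

Let $u$ be given by Lemma \ref{l:cone} and put $U=\nabla^2u-g$. Then $\tr U=0$ and $\dv U=\Ric(\nabla u,\cdot)$. With a cutoff $\chi$ equal to $1$ on $B_1$ and supported in $B_2$,
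\[
\int\langle T',U\rangle=\int\chi\langle\nabla^2w-E,U\rangle=-\int\big(\chi\Ric(\nabla u,\nabla w)+U(\nabla\chi,\nabla w)+\chi\langle E,U\rangle\big).
\]
By Cauchy--Schwarz, applied also to the nonnegative form $\Ric_\delta$, the right side is at most $\Psi Q\le\Psi$. Therefore
\begin{align*}
n\int\zeta\mu-\Psi\le\int\langle S',\nabla^2u\rangle&=-\int\zeta'S(\nabla d,\nabla u)-\int\zeta\langle\dv S,\nabla u\rangle\\
&\le-\int(d+\Psi)\,\zeta'\mu+C\tau^{2/3},
\end{align*}
where we used $\zeta'\le0$ and $0\le S\le\mu g$. This proves the proposition.
\end{proof}

\section{Harmonic coordinates and first variation}\label{s:harm}

\subsection{Limit spaces}
We write $\BB_r$ for Euclidean balls and put $a=\beta/2$. For a metric in coordinates let $J=\sqrt{\det g}$ and $\fg^{ij}=Jg^{ij}$. The coordinates are harmonic exactly when $\partial_i\fg^{ij}=0$. In that case
\[
L:=J\Delta=\partial_i\fg^{ij}\partial_j=\fg^{ij}\partial_i\partial_j .
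\]
The usual formula for the Ricci tensor shows that every smooth function $\Phi$ of the matrix $g$ satisfies an identity of the form
\begin{equation}\label{e:ricci}
L\,\Phi(g)=\Phi_1(g)*\Ric+\Phi_2(g)*\partial g*\partial g .
\end{equation}
A \emph{good chart} of radius $r$ at $x$ is a harmonic coordinate chart onto $\BB_r$, centered at $x$, in which $|g-I|\le\eta_0$. The small constant $\eta_0=\eta_0(n,\beta)$ is fixed in the next lemma. Let $\rho(x)$ be the supremum of the radii $r\le1/\kappa$ of good charts at $x$. It is a positive continuous function.

\begin{lemma}\label{l:chart}
In a good chart of radius $1$ of a manifold in $\cM(1)$,
\[
\|g\|_{C^a(\BB_{1/2})}\le C,\qquad\int_{\BB_r(x)}\big(|\partial g|^2+|\Ric|\big)\le Cr^{n-1+\beta}\quad\text{for }x\in\BB_{1/2},\ r\le\tfrac14 .
\]
Given such charts of manifolds in $\cM(\kappa_i)$, $\kappa_i\to0$, a subsequence of the metrics converges on $\BB_{1/2}$, uniformly and in $H^1_{\rm loc}$, to a smooth Ricci-flat metric.
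\end{lemma}

\begin{proof}
Testing \eqref{e:ricci} with $\chi^2(g-I)$ gives $\int_{\BB_{7/8}}|\partial g|^2\le C$ if $\eta_0$ is small. Let $\tilde g$ be the Euclidean harmonic function on $\BB_r(x)$ with the boundary values of $g$. Then $|g-\tilde g|\le2\eta_0$, and testing with $g-\tilde g$ gives
\[
\int_{\BB_r(x)}|\partial(g-\tilde g)|^2\le C(n)\eta_0\int_{\BB_r(x)}\big(|\partial g|^2+|\Ric|\big).
\]
Hence, for $s<r$,
\[
\int_{\BB_s(x)}|\partial g|^2\le C(n)\big((s/r)^N+\eta_0\big)\int_{\BB_r(x)}|\partial g|^2+Cr^{N-2+\beta}.
\]
Campanato's iteration lemma and Morrey's lemma \cite{Gi} give both estimates.

A subsequence thus converges uniformly and weakly in $H^1$ to some $\bar g$. Testing with $\chi^2(g_i-\bar g)$ shows that the convergence is strong in $H^1_{\rm loc}$. So $\bar g$ is a H\"older continuous weak solution of \eqref{e:ricci} with $\Ric=0$. It is therefore smooth \cite{Gi}.
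\end{proof}

By a \emph{limit space} we mean a pointed Gromov--Hausdorff limit $(M_\infty,x)$ of manifolds $(M_i,x_i)$ with $M_i\in\cM(\kappa_i)$ and $\kappa_i\to0$. Let $\cR$ be the set of points having $\R^N$ as a tangent cone, and let $\cS$ be its complement. We use the following facts from \cite{CC1,CC2}.
\begin{itemize}
\item Volumes of balls converge to their $\mathcal H^N$-measures.
\item If $r^{-N}\mathcal H^N(B_r(y))$ is constant in $r$, then $M_\infty$ is a metric cone with vertex $y$.
\item If no tangent cone is of the form $\R^{N-2}\times C(S^1_\ell)$, where $S^1_\ell$ is a circle of length $\ell<2\pi$, then $\dim_{\mathcal H}\cS\le N-3$.
\end{itemize}
For bounded Ricci curvature, the next proposition is contained in the work of M. Anderson \cite{An} and of Cheeger and Naber \cite{CN}. We follow their arguments.

\begin{proposition}\label{p:structure}
In a limit space, $\cR$ is open and is a smooth Ricci-flat manifold, and $\dim_{\mathcal H}\cS\le n-2$. If $y_i\to y\in\cR$, then $\liminf\rho(y_i)>0$.
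\end{proposition}

\begin{proof}
By Lemma \ref{l:chart} and Schauder estimates, uniformly convergent harmonic functions converge in $C^1$ in good charts of a fixed radius. This applies in particular to the transition maps.

\emph{Step 1.} There is $\delta>0$ such that $\rho(x)\ge\delta$ whenever $M\in\cM(\delta)$ and $B_1(x)$ is $\delta$-close to $\BB_1$ in the Gromov--Hausdorff sense. Otherwise take counterexamples with $\delta\to0$. Choose $y_i$ minimizing $\rho(y)/(\frac12-d(x_i,y))$ on $B_{1/2}(x_i)$, and rescale so that $\rho(y_i)=1$. Then $\rho\ge\frac12$ on larger and larger balls around $y_i$, so the limit is a complete smooth Ricci-flat manifold. Its balls have Euclidean volume, so it is $\R^N$. Harmonic functions approximating the linear coordinates converge in $C^1$, and they give good charts of radius $2$ at $y_i$. This is a contradiction.

Step 1 and Lemma \ref{l:chart} prove everything except the dimension bound.

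\emph{Step 2.} Tangent cones of limit spaces are limit spaces. So it suffices to exclude $M_\infty=\R^{N-2}\times C(S^1_\ell)$ with $\ell<2\pi$ and $x$ a vertex. The Slicing Theorem of \cite{CN}, which assumes only a lower Ricci bound, provides harmonic maps $z_i:B_2(x_i)\to\R^{N-2}$ converging to the projection, values $s_i\to0$ and numbers $\epsilon_i\to0$ with the following property. On every ball of radius at most $1$ centered on $Z_i=z_i^{-1}(s_i)\cap\overline B_{1/2}(x_i)$, the map $z_i$ becomes an $\epsilon_i$-splitting map after a linear transformation.

By Step 1, away from $x$ the sets $Z_i$ converge in $C^1$ to the cone $C(S^1_\ell)$, and $\rho$ stays bounded below there. On the other hand $\rho\to0$ at points converging to $x$. So the minimum of $\rho$ on $Z_i$ tends to $0$, and it is attained at points $y_i\to x$.

Rescale so that $\rho(y_i)=1$. The new limit splits as $\R^{N-2}\times Y$, and the transformed maps converge to the projection. Near any limit of points of $Z_i$, the space is smooth and Ricci-flat and the maps converge in $C^1$. Hence such limits form an open and closed subset of a fiber $Y$. Thus $Y$ is a complete flat surface with quadratic area growth, and the limit is $\R^N$. Step 1, applied at large scales, now contradicts $\rho(y_i)=1$.
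\end{proof}

\subsection{Corrected vector fields}
For a hyperplane $P\subset T_xM$ we write $\dv^g_PY=\tr_P\nabla Y$. This quantity contains the first derivatives of $g$, for which we have no pointwise bound. The following proposition removes them.

\begin{proposition}\label{p:corr}
Let $g,\bar g$ be smooth metrics on $\overline\BB_5$ with eigenvalues in $[\frac12,2]$, such that the coordinates are harmonic for both, and let $\|g\|_{C^a}+\|\bar g\|_{C^1}\le A$. Put
\[
f=\log(J/\bar J),\qquad\fh=\fg-\bar\fg,\qquad m=|Lf|+|L\fh|,
\]
where $L$ is the operator of $g$ and $m$ is extended by zero. Suppose that
\[
\sup|g-\bar g|\le\eta,\qquad\int_{\BB_r(x)}m\le\eta\,r^{n-1+a}\quad\text{for all }x,r .
\]
If $\eta\le\eta_1(n,a,A)$, then for each $Y\in C^1_c(\BB_1,\R^N)$ with $\|Y\|_{C^1}\le1$ there is $X\in C^1_c(\BB_2,\R^N)$ such that
\[
|X|\le C,\qquad\dv^g_PX\ge\dv_P^{\bar g}Y-C\eta
\]
at every point and for every hyperplane $P$. Here $C=C(n,a,A)$.
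\end{proposition}

\begin{proof}
Fix $x\in\BB_2$ and $P=\ker\xi$, where $\xi$ is a covector of unit length for $g(x)$. Taking the trace of $\frac12\mathcal L_Xg$ over $P$ gives
\begin{equation}\label{e:divP}
\dv_P^gX=\tr_P\partial X+\tfrac12\partial_X\log J+\tfrac1{2J}(\partial_X\fg)(\xi,\xi).
\end{equation}
Here $\tr_P\partial X=(\delta^i_j-g^{ik}\xi_k\xi_j)\partial_iX^j$. All errors will be measured by
\[
D=\int\Big(\frac{|\xi(x-y)|^2}{|x-y|^{n+2}}+\frac1{|x-y|^{n-a}}\Big)m(y)\,dy .
\]

\emph{Step 1: freezing the coefficients.} Let $u$ be $f$ or a component of $\fh$. Write $u$ as a Green potential plus an $L$-harmonic function. The gradient bound for the Green function of an operator with H\"older coefficients \cite{GW} gives
\[
|\partial u(y)|\le C\eta+C\int|y-z|^{-n}m(z)\,dz\qquad\text{on }\BB_4 .
\]
Consequently $\int_{\BB_4}|x-y|^{a-N}|\partial u(y)|\,dy\le C(\eta+D)$.

Let $L_x=\fg^{ij}(x)\partial_i\partial_j$, and let $\chi\in C_c^\infty(\BB_4)$ equal $1$ on $\BB_3$. Let $k(y)$ be smooth for $y\ne x$ and homogeneous of degree $-n$ in $y-x$. We claim that
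\begin{equation}\label{e:freeze}
\int k\,L_x(\chi u)=\int k\,\chi\,Lu+O(\eta+D).
\end{equation}
Indeed $(L_x-L)(\chi u)=\partial_i\big((\fg^{ij}(x)-\fg^{ij})\partial_j(\chi u)\big)$. After one integration by parts, this term contributes at most $C\int|x-y|^{a-N}|\partial(\chi u)|$. The term $L(\chi u)-\chi Lu$ is supported away from $x$ and is bounded by $C(|u|+|\partial u|)$. This proves \eqref{e:freeze}.

For a constant metric $\gamma$ and a vector $e$ put $k_{\gamma,e}(z)=c\,\langle z,e\rangle_\gamma|z|_\gamma^{-N}$, where $c=|S^n|^{-1}$. When $\gamma=g(x)$, this is the derivative in the direction $e$ of the fundamental solution of $L_x$. From now on let $|e|\le1$ and $k(y)=k_{g(x),e}(x-y)$. Then
\begin{equation}\label{e:repr}
\partial_eu(x)=\int k\,L_x(\chi u).
\end{equation}

\emph{Step 2: the term in $\fh$.} Let $\ell(y)=\xi(y-x)$, and consider the $1$-form $\omega=k\ell\,d\ell-\frac12\ell^2dk$. It belongs to $W^{1,1}_{\rm loc}$, and
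\[
\tfrac12(\partial_i\omega_j+\partial_j\omega_i)=k\,\xi_i\xi_j-\tfrac12\ell^2\partial_i\partial_jk .
\]
Since $\partial_i\fh^{ij}=0$, the divergence of $L_x(\chi\fh)$ is $L_x(\fh^{ij}\partial_i\chi)$. This is supported away from $x$, so its pairing with $\omega$ is $O(\eta)$. By \eqref{e:repr},
\[
(\partial_e\fh)(\xi,\xi)=\tfrac12\int\ell^2\,\partial_i\partial_jk\;L_x(\chi\fh^{ij})+O(\eta).
\]
The new kernel is again homogeneous of degree $-n$, and it is bounded by $C\ell^2|x-y|^{-n-2}$. Hence \eqref{e:freeze} gives
\begin{equation}\label{e:hterm}
|(\partial_e\fh)(\xi,\xi)|\le C(\eta+D).
\end{equation}

\emph{Step 3: the term in $f$.} Consider the Stokes kernel
\[
W_{\gamma,e}(z)=c\Big(\frac{\langle z,e\rangle_\gamma\,z}{|z|_\gamma^{n+1}}+\frac e{(n-1)|z|_\gamma^{n-1}}\Big).
\]
For $\gamma=g(x)$, direct differentiation gives
\[
\tr_P\partial W_{\gamma,e}=-k_{\gamma,e}+Nc\,\langle z,e\rangle_\gamma\,\xi(z)^2\,|z|_\gamma^{-n-3}.
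\]
For $X\in C^a(\overline\BB_5,\R^N)$ define
\[
\mathcal KX(x)=\tfrac12\int W_{g(y),X(y)}(x-y)\,\chi(y)\,Lf(y)\,dy .
\]
This field is $C^1$, because $Lf$ is bounded. The growth condition on $m$ gives $\|\mathcal KX\|_{C^a}\le C\eta\sup|X|$. Differentiate under the integral, and then replace $g(y)$ and $X(y)$ by $g(x)$ and $X(x)$. This changes the kernel by at most $C\|X\|_{C^a}|x-y|^{a-n}$. So \eqref{e:freeze} and \eqref{e:repr} yield
\begin{equation}\label{e:fterm}
\big|\tr_P\partial(\mathcal KX)+\tfrac12\partial_Xf\big|\le C\|X\|_{C^a}(\eta+D).
\end{equation}

\emph{Step 4: absorbing $D$.} For $\gamma=g(x)$ we have
\[
\tr_P\partial\big(z|z|_\gamma^{-n}\big)=n\,\xi(z)^2|z|_\gamma^{-n-2},\qquad\tr_P\partial\big(z|z|_\gamma^{a-n}\big)\ge a|z|_\gamma^{a-n}.
\]
Replacing $\gamma$ by $g(y)$, with $z=x-y$, changes the first expression by at most $C|z|^{a-n}$ and the second by at most $C|z|^{2a-n}\le\frac a2|z|^{a-n}+C$. Note that $\int m\le C\eta$. Hence, for a large constant $C_0$, the $C^1$ field
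\[
Z(x)=\int\big(1+C_0|x-y|^a_{g(y)}\big)\frac{x-y}{|x-y|^n_{g(y)}}\,m(y)\,dy
\]
satisfies $\tr_P\partial Z\ge C^{-1}D-C\eta$. Also $\|Z\|_{C^a}\le C\eta$.

Let $C_1$ be a large constant, and let $\eta$ be so small that $C_1\eta\le1$ and $\|\mathcal K\|\le\frac12$ on $C^a$. Solve
\[
\tilde X=Y+C_1Z+\mathcal K\tilde X .
\]
The solution is $C^1$ and does not depend on $x$ or $P$. It satisfies $|\tilde X-Y|\le CC_1\eta$, and $\|\tilde X\|_{C^a}\le C$ with $C$ independent of $C_1$. Substitute $\log J=f+\log\bar J$ and $\fg=\fh+\bar\fg$ in \eqref{e:divP}. By \eqref{e:hterm} and \eqref{e:fterm},
\[
\dv_P^g\tilde X\ge\dv_P^{\bar g}Y+(C^{-1}C_1-C)D-CC_1\eta\qquad\text{on }\BB_2 .
\]
Fix $C_1$ so that the coefficient of $D$ is nonnegative. Finally multiply $\tilde X$ by a cutoff equal to $1$ on $\BB_1$ and supported in $\BB_2$. This produces an error $O(\eta)$, since $|\tilde X|\le C\eta$ outside $\BB_1$.
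\end{proof}

From now on a \emph{varifold} is an $n$-varifold $V$ with locally bounded first variation \cite{Al,Si}. We write $\mu=\|V\|$ and $\sigma=\|\delta V\|$, so that $|\int\dv_PX\,dV|\le\int|X|\,d\sigma$. In the situation of Proposition \ref{p:corr}, every varifold for the metric $g$ satisfies
\begin{equation}\label{e:approx}
\int\dv_P^{\bar g}Y\,dV\le C\sigma(\BB_2)+C\eta\,\mu(\BB_2).
\end{equation}

\begin{corollary}\label{c:stat}
Let $M_i\to M_\infty$ be a limit space. Let $V_i$ be varifolds in $M_i$ such that, on each ball around $x_i$, the masses $\mu_i$ are bounded and $\sigma_i\to0$. Then a subsequence converges on $\cR$ to a varifold which is stationary in $\cR$.
\end{corollary}

\begin{proof}
We take weak limits in good charts. These limits are compatible, since the transition maps converge in $C^1$. In a slightly smaller chart, rescaled to $\BB_5$, let $\bar g$ be the limit of the metrics $g_i$. By \eqref{e:ricci} and Lemma \ref{l:chart}, the functions $m_i$ tend to $0$ in $L^1$ and satisfy $\int_{\BB_r(x)}m_i\le C'r^{n-1+2a}$. So Proposition \ref{p:corr} applies with constants $\eta_i\to0$. Now let $i\to\infty$ in \eqref{e:approx}, for $Y$ and for $-Y$.
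\end{proof}

\section{Density estimates under volume noncollapsing}\label{s:density}

\begin{theorem}\label{t:density}
Let $V$ be a varifold in $M\in\cM(1)$. For all $x\in M$ and $0<r\le R\le1$,
\[
\frac{\mu(B_r(x))}{r^\alpha}\le C\Big(\frac{\mu(B_R(x))}{R^\alpha}+\sup_{r\le s\le R}\frac{\sigma(B_s(x))}{s^{\alpha-1}}\Big).
\]
\end{theorem}

The proof is by contradiction, and it uses two lemmas on limit spaces. The first one prevents mass from disappearing into the singular set.

\begin{lemma}\label{l:nomass}
Let $\mu,\nu$ be Radon measures on a limit space. Suppose that, for all $y$ in a bounded open set $\Omega$ and all $s\le1$,
\[
\mu(B_s(y))\le s^\alpha\Big(\Lambda+\sup_{s\le t\le1}t^{1-\alpha}\nu(\overline B_t(y))\Big).
\]
Then $\mu(\cS\cap\Omega)=0$.
\end{lemma}

\begin{proof}
Let $\Omega'$ be the set of $y\in\Omega$ where $\sup_{t\le1}t^{1-\alpha}\nu(\overline B_t(y))=\infty$. On $\Omega\setminus\Omega'$ the upper $\alpha$-density of $\mu$ is finite. Since $\mathcal H^\alpha(\cS)=0$, it suffices to show that $\mu(\Omega')=0$.

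Let $\lambda\ge\Lambda$ be large and let $y\in\Omega'$. Among the radii $s\le1$ with $\nu(\overline B_s(y))\ge\lambda s^{\alpha-1}$, choose one which exceeds half of their supremum. Then $s\le C'\lambda^{-1/(\alpha-1)}$, with $C'$ independent of $y$ and $\lambda$. Moreover
\[
\mu(B_{6s}(y))\le2\lambda(6s)^\alpha\le Cs\,\nu(\overline B_s(y)).
\]
Vitali's covering lemma gives $\mu(\Omega')\le C''\lambda^{-1/(\alpha-1)}$. Let $\lambda\to\infty$.
\end{proof}

We say that $\mu$ is \emph{$\alpha$-bounded} near a point if $\mu(B_r(y))\le\Lambda r^\alpha$ for some $\Lambda$ and all balls contained in some neighborhood of that point. The second lemma is a Liouville theorem.

\begin{lemma}\label{l:liouville}
Let $(M_\infty,x)$ be a limit space. Let $V$ be a stationary varifold in $\cR$, with $\mu(B_R(x))\le C'R^\alpha$ for all $R\ge1$. Assume one of the following:
\begin{enumerate}
\item $\mu$ is $\alpha$-bounded near every point of $M_\infty$;
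\item $M_\infty$ is a metric cone, and $\mu$ is $\alpha$-bounded near every point which is not a vertex.
\end{enumerate}
Then $V=0$.
\end{lemma}

\begin{proof}
Suppose that $V\ne0$. We begin with a cutoff construction. Let $Z\subset\cS$ be compact, with $\mu$ $\alpha$-bounded near each of its points. Since $\dim Z\le n-2<\alpha-\frac32$, we can cover $Z$ by finitely many balls $B_{r_j}$ with $\sum r_j^{\alpha-3/2}$ arbitrarily small. Take the minimum of the usual cutoffs for these balls and smooth it on $\cR$. This gives functions $0\le\phi\le1$, vanishing near $Z$, such that
\begin{equation}\label{e:cut}
\phi\to1\ \text{ on }\cR,\qquad\int|\nabla\phi|^{3/2}d\mu\to0 .
\end{equation}

\emph{Case (1).} Define $F$ by \eqref{e:F} with center $x$. We claim that for each $\epsilon>0$ there is $R_0$ such that
\begin{equation}\label{e:almost}
-RF'(R)\le2\epsilon R^{-n}\mu(B_{2R}(x))\qquad\text{for }R\ge R_0 .
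\end{equation}
The ratio $R^{-N}\mathcal H^N(B_R(x))$ converges as $R\to\infty$. So, if $R$ is large and we rescale to $R=1$, then \eqref{e:conical} holds on $M_i$ for large $i$, with $\delta=\delta(\epsilon)$. We also normalize $\mu(B_2)=\frac12$. We now approximate $V$ by stresses on $M_i$.

Take $\phi$ as in \eqref{e:cut} for $Z=\cS\cap\overline B_2$. Let $V'$ be $\phi^2V$ multiplied by a cutoff equal to $1$ on $B_{3/2}$ and supported in $B_2$. Then $V'$ has compact support in $\cR$. On $B_{3/2}$ we have $\sigma'\le b\,\mu'$, where $b=2|\nabla\phi|/\phi$, and $\int b^{3/2}d\mu'$ is as small as we wish.

Let $\Pi_{zy}$ denote parallel transport from $z$ to $y$, and let $k_t(z,y)=t^{-N}k(d(z,y)^2/t^2)$ be a nonnegative mollifier. For small $t$ define
\[
T_t(y)=\int k_t(z,y)\;\Pi_{zy}\xi\otimes\Pi_{zy}\xi\;dV'(z,\xi^\perp).
\]
We have $\nabla_yk_t=-\Pi_{zy}\nabla_zk_t$. The covariant derivatives of $\Pi$ are $O(t)$ on the support of $k_t$, with a constant depending on $\phi$. Hence, for a unit vector $e$ at $y$,
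\[
\langle\dv S_t(y),e\rangle=-\delta V'\big(k_t(\cdot,y)\,\Pi_{y\,\cdot}\,e\big)+O(t)\,\mu_t(y).
\]
By H\"older's inequality,
\[
\limsup_{t\to0}\int_{B_{5/4}}|\dv S_t|^{3/2}\mu_t^{-1/2}\le\int b^{3/2}d\mu'.
\]
Moreover $\mu_t\le\Lambda t^{\alpha-N}$ and $\int_{B_r(y)}\mu_t\le\Lambda r^\alpha$, with $\Lambda$ independent of $\phi$ and of small $t$.

Split $T_t$ by a partition of unity into finitely many pieces, each supported in a limit of good charts. Copy each piece to $M_i$ through the corresponding chart, sum the copies, and add $tg_i$. Call the result $T_i$. The metrics converge uniformly and in $H^1$, and the transition maps converge in $C^1$. So $\tr T_i\to\mu_t+Nt$ uniformly, and $\dv S_i\to\dv S_t$ in $L^2$.

Choose first $\phi$, then $t$, then $i$. The stress $T_i$ satisfies the hypotheses of Proposition \ref{p:general}, with a fixed multiple of $\Lambda$. Letting $i\to\infty$, $t\to0$ and $\phi\to1$, we obtain \eqref{e:almost}.

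The right side of \eqref{e:almost} is at most $C\epsilon F(4R)$. The number $G=\sup_{R\ge R_0}R^{n-\alpha}F(R)$ is finite and positive, and $F(R)\to0$ as $R\to\infty$. Integration from $R$ to $\infty$ gives
\[
F(R)\le C\epsilon\int_R^\infty F(4s)\,\frac{ds}s\le\frac{C\epsilon}{n-\alpha}\,G\,R^{\alpha-n}.
\]
For small $\epsilon$ this says that $G\le G/2$, a contradiction.

\emph{Case (2).} If $M_\infty=\R^N$, the classical monotonicity formula gives a contradiction. Otherwise write $M_\infty=\R^j\times C(Y)$ with $j$ maximal. By the cone splitting principle \cite{CN0}, the set of vertices is $\cC=\R^j\times\{o\}$. It is contained in $\cS$, so $j\le n-2$.

Let $\varrho$ be the distance from $\cC$, and let $d$ be the distance from a fixed vertex. Both functions are smooth on $\cR$. There $\nabla^2(d^2/2)=g$, and $\varrho\nabla^2\varrho$ is an orthogonal projection of rank $n-j\ge2$. In particular $\dv_P\nabla\varrho\ge1/\varrho$ for every hyperplane $P$.

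By \eqref{e:cut}, $V$ is stationary for every $C^1$ field on $\cR$ which is bounded together with its derivative, and whose support is relatively compact in $M_\infty\setminus\cC$. Let $\psi$ be smooth and nondecreasing, with $\psi=0$ on $[0,1]$ and $\psi=1$ on $[2,\infty)$. Test with $\zeta(d/R)\psi(\varrho/s)\nabla\varrho$. The term containing $\psi'$ is nonnegative, so letting $s\to0$ gives
\[
\int\frac{\zeta(d/R)}\varrho\,d\mu\le\frac CR\,\mu(\{d<R\})\qquad\text{for all }R .
\]
Hence $s^{-1}\mu(\{\varrho\le2s,\ d\le R\})\to0$ as $s\to0$. Now test with $\zeta(d/R)\psi(\varrho/s)\nabla(d^2/2)$. The term containing $\psi'$ tends to $0$, and we obtain $F'(R)\ge0$ for all $R$. This is impossible, since $F$ is positive somewhere and tends to $0$ at infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:density}]
Let $\omega(y,r)\le1$ be the ratio between $|B_r(y)|$ and the volume of an $r$-ball in the space form with $\Ric=-g$. It is nonincreasing in $r$. For $\vartheta>0$ consider the following statement.

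\smallskip
\noindent$(\mathrm S_\vartheta)$\quad There is a constant $A$ with this property. Let $M\in\cM(1)$, and let $B=B_R(o)$, $R\le1$, satisfy $\omega(y,R)\ge\vartheta$ for all $y\in B$. Put $R_y=R-d(o,y)$. Then every varifold satisfies
\begin{equation}\label{e:S}
\frac{\mu(B_r(y))}{r^\alpha}\le A\Big(\frac{\mu(B)}{R_y^\alpha}+\sup_{s\ge r}\frac{\sigma(B_s(y)\cap B)}{s^{\alpha-1}}\Big)\qquad\text{for }y\in B,\ 0<r\le R_y .
\end{equation}

\smallskip
This statement is vacuous for $\vartheta>1$. For small $\vartheta$ the condition on $B$ always holds, and \eqref{e:S} with $y=o$ is the theorem. Let $\vartheta_*$ be the infimum of those $\vartheta$ for which $(\mathrm S_\vartheta)$ holds, and suppose that $\vartheta_*>0$.

For fixed $M$, $B$ and $V$, the best constant in \eqref{e:S} is finite. This follows from $\alpha<n$ and the classical monotonicity inequality
\[
r^{-n}\mu(B_r(y))\le C't^{-n}\mu(B_t(y))+C'\int_r^ts^{-n}\sigma(B_s(y))\,ds,
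\]
which holds at small scales on a compact subset of a smooth manifold. So there are configurations with thresholds $\vartheta_i\uparrow\vartheta_*$ and finite best constants $A_i\to\infty$. Choose $(x_i,r_i)$ at which the left side of \eqref{e:S} is positive and at least half of the right side. Then $(R_{x_i}/r_i)^\alpha\ge A_i/2$, and in particular $r_i\to0$.

Rescale the metric so that $r_i=1$, and multiply the varifold by a constant so that $\mu_i(B_1(x_i))=1$. A subsequence of $(M_i,x_i)$ converges to a limit space $(M_\infty,x)$. Let $\nu_i$ be the restriction of $A_i\sigma_i$ to $B$. By the choice of $(x_i,r_i)$,
\[
A_i\,\mu_i(B)\,R_{x_i}^{-\alpha}\le2,\qquad\nu_i(B_s(x_i))\le2s^{\alpha-1}\quad\text{for }s\ge1 .
\]
In particular $\sigma_i\to0$ on bounded sets. Since $R_{x_i}\to\infty$, for bounded $s$, for $y$ at bounded distance from $x_i$ and for large $i$, \eqref{e:S} gives
\[
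\mu_i(B_s(y))\le s^\alpha\Big(3+\sup_{t\ge s}t^{1-\alpha}\nu_i(B_t(y))\Big).
\]
So we may assume that $\mu_i\to\mu$ and $\nu_i\to\nu$, with
\[
\mu(\overline B_1(x))\ge1,\qquad\mu(B_s(x))\le5s^\alpha\quad\text{for }s\ge1 .
\]
The hypothesis of Lemma \ref{l:nomass} holds on every bounded open set, and hence $\mu(\cS)=0$. By Corollary \ref{c:stat}, $\mu$ is the mass of a nonzero stationary varifold in $\cR$.

By volume convergence, $\mathcal H^N(B_r(z))\ge\vartheta_*|\BB_r|$ for all balls of $M_\infty$. Let $\cC$ be the set of points $z$ for which equality holds for all $r$.

Suppose that $z\notin\cC$, and let $z_i\to z$. By volume convergence and the monotonicity of $\omega$, there is $\vartheta'>\vartheta_*$ such that a ball of fixed small radius around $z_i$ satisfies the hypothesis of $(\mathrm S_{\vartheta'})$ for large $i$. That statement is true, and $\sigma_i\to0$. Therefore $\mu$ is $\alpha$-bounded near $z$.

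If $\cC$ is empty, we are in case (1) of Lemma \ref{l:liouville}. Otherwise $M_\infty$ is a metric cone and every point of $\cC$ is a vertex, so we are in case (2). In both cases $\mu=0$, a contradiction.
\end{proof}

\section{Michael--Simon type inequalities}\label{s:MS}

We first prove an isoperimetric inequality for varifolds. Theorem \ref{t:density} loses a small power of the radius, but it places a definite part of the mass in a good chart. There we recover the exact exponent.

\begin{theorem}\label{t:varifold}
Let $V$ be a rectifiable varifold of finite mass in $M\in\cM(1)$, with density at least $1$ almost everywhere. Then
\[
\mu(M)^{\frac{n-1}n}\le C\big(\sigma(M)+\mu(M)\big).
\]
\end{theorem}

\begin{proof}
Suppose that the inequality fails with constant $i$ for a varifold $V_i$ in $M_i$. Put $R_i=\mu_i(M_i)/(\sigma_i+\mu_i)(M_i)\le1$, so that $\mu_i(M_i)^{1/n}\le R_i/i$. Take $R_i/\sqrt i$ as the new unit of length. Then
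\[
M_i\in\cM(i^{-1/2}),\qquad\sigma_i(M_i)\le\mu_i(M_i)\le i^{-n/2}.
\]
By Fubini's theorem and the volume bounds, there is $x_i$ such that
\[
0<(\mu_i+\sigma_i)(B_4(x_i))\le C\mu_i(B_1(x_i)).
\]
Divide $V_i$ by $\mu_i(B_1(x_i))$. The new varifold has mass $1$ in $B_1(x_i)$, and
\begin{equation}\label{e:dense}
\text{its density is at least $i^{n/2}$ almost everywhere.}
\end{equation}

Pass to a limit space, and to weak limits of the restrictions of $\mu_i$ and $\sigma_i$ to $B_4(x_i)$. By Theorem \ref{t:density} with $R=1$ and Lemma \ref{l:nomass}, the limit $\mu$ does not charge $\cS\cap B_2(x)$. Since $\mu(\overline B_1(x))\ge1$, its support contains a point of $\cR\cap B_2(x)$.

Consider good charts of a fixed small radius converging to a chart at this point. In the rest of the proof, constants may depend on the sequence but not on $i$. Fix $s$ much smaller than the radius of the charts. Then $\mu_i(\BB_s)\ge c>0$ for large $i$. By Besicovitch's covering theorem, if $\lambda$ is a large constant, then the points $y\in\BB_s$ such that
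\[
\sigma_i(\overline\BB_t(y))\le\lambda\,\mu_i(\overline\BB_t(y))\qquad\text{for all }t\le4s
\]
form a set of positive $\mu_i$-measure. Choose such a point at which \eqref{e:dense} holds. Make an affine change of coordinates so that $y=0$ and $g(0)=I$. Its linear part is close to the identity.

Put $F(t)=t^{-n}\int\zeta(|z|/t)\,d\mu_i(z)$. For $t\le s$, dilate $\BB_{5t}$ to $\BB_5$. By \eqref{e:ricci} and Lemma \ref{l:chart}, Proposition \ref{p:corr} applies with $\bar g=I$ and $\eta=Ct^a$. The field $Y=\zeta(|z|)z$ satisfies $\dv_P^{I}Y\ge n\zeta(|z|)+|z|\zeta'(|z|)$. So \eqref{e:approx} gives
\[
-tF'(t)\le Ct^{-n}\big(t\,\sigma_i(\BB_{2t})+t^a\mu_i(\BB_{2t})\big)\le C(\lambda t+t^a)F(8t).
\]
The function $F$ is bounded on $[s,8s]$. Hence $F^*(t)=\sup_{[t,8s]}F$ satisfies
\[
F^*(t)\le C+C\int_t^s(\lambda+r^{a-1})F^*(r)\,dr .
\]
By Gronwall's lemma, $F\le C$ on $(0,s]$. For large $i$ this contradicts \eqref{e:dense}.
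\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We may assume that $M$ is connected, so that $M\in\cM(C/r_0)$. For almost every $t>0$, the set $\Sigma_t=\{h>t\}$ has piecewise smooth boundary. Its image is an integral varifold of mass $|\Sigma_t|$, with $\sigma(M)\le|\partial\Sigma_t|+\int_{\Sigma_t}|H|$. After rescaling, Theorem \ref{t:varifold} gives
\[
|\Sigma_t|^{\frac{n-1}n}\le C\Big(|\{h=t\}|+|\{h>t\}\cap\partial\Sigma|+\int_{\Sigma_t}\big(|H|+r_0^{-1}\big)\Big).
\]
By Minkowski's inequality, $\|h\|_{n/(n-1)}\le\int_0^\infty|\Sigma_t|^{\frac{n-1}n}dt$. Integration in $t$ and the coarea formula yield \eqref{e:MS}.
\end{proof}

\section{Isoperimetric and geometric consequences}

\begin{proof}[Proof of Corollary \ref{c:classes}]
In cases (1) and (2), condition \eqref{e:hyp2} follows from H\"older's inequality and the upper volume bound.

In case (3), M. Anderson and J. Cheeger \cite{AC} provide harmonic charts of uniform size around every point, in which $g$ is uniformly elliptic and bounded in $C^{1/2}$. In particular unit balls are noncollapsed. Put $\Phi=\sum_jg^{jj}=\sum_j|\nabla x^j|^2$. Bochner's formula and the lower Ricci bound give $\Scal\le C(L\Phi+C)$ with $L\Phi+C\ge0$. Let $\chi$ be a cutoff equal to $1$ on $\BB_r$ and supported in $\BB_{2r}$. Then $|L\chi|\le Cr^{-2}$, and
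\[
\int\chi\,L\Phi=\int(\Phi-\Phi(0))\,L\chi\le Cr^{n-1+\frac12}.
\]
This is \eqref{e:hyp2} with $\beta=\frac12$ for small radii. The remaining radii $r\le1$ are handled by covering.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:flat}]
The hypotheses of Theorem \ref{t:main} hold for every $r_0$, with the same constants. Letting $r_0\to\infty$ gives \eqref{e:MS} without the lower-order term, and $h=1$ gives (1) and (2). In the same way, Theorem \ref{t:varifold} holds without the term $\mu(M)$ on the right.

For (3), minimize mass among locally integral currents with boundary $\Gamma$. A minimizer of finite mass exists by the compactness theorem \cite{Si}. Compare it with its image under the flow of a compactly supported vector field, corrected by the cylinder swept out by $\Gamma$. This shows that its varifold satisfies $\sigma\le\|\Gamma\|$. Now apply Theorem \ref{t:varifold}.
\end{proof}

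The diameter estimate of P. Topping \cite{To} was adapted to inequalities with a lower-order term in \cite[Section 5]{IRV}. That argument uses the ambient manifold only through \eqref{e:MS}, so it gives the following.

\begin{corollary}
Under the assumptions of Theorem \ref{t:main}, every closed connected immersed hypersurface satisfies
\[
\operatorname{diam}_{\rm int}(\Sigma)\le C(n,v,K,\beta)\Big(\int_\Sigma|H|^{n-1}+\frac{|\Sigma|}{r_0^{n-1}}\Big).
\]
\end{corollary}

For $n\ge3$, $\Ric\ge0$ and $\mathrm{AVR}>0$, such a bound was obtained in \cite{De}. The corollary also covers surfaces, for which the mean curvature enters in $L^1$.

\begin{remark}\label{r:codim}
The restriction to hypersurfaces is necessary; compare \cite[Remark 1.5]{De}. The Eguchi--Hanson manifold $E$ is a Ricci-flat $4$-manifold with $\mathrm{AVR}=\frac12$, and it contains a totally geodesic $2$-sphere. For $n,m\ge2$ consider the totally geodesic submanifolds
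\[
\Sigma_R=S^2\times\BB_R^{n-2}\subset E\times\R^{n+m-4}.
\]
If $n=2$, then $\Sigma_R$ is closed. If $n>2$, then $|\partial\Sigma_R|\,|\Sigma_R|^{-\frac{n-1}n}$ is a constant multiple of $R^{-2/n}$. So the isoperimetric inequality fails for all $n\ge2$ and $m\ge2$. By scaling the metric down, one sees that Theorem \ref{t:main} fails in these codimensions as well.
\end{remark}

\end{document}
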